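# A limit law for the maximum of the subcritical DG chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integer-valued Gaussian field, or DG model, on a ring of $N$ sites with couplings $\beta J(r)$, where $J(r)\sim r^{-2}$. For every $\beta<2$ we prove that the maximum, centered at a point within bounded distance of $\pi^{-1}\sqrt{2/\beta}\,(\log N-\frac34\log\log N)$, is asymptotically a randomly shifted discrete Gumbel variable. The shift is given by the total mass of critical Gaussian multiplicative chaos on the circle. The range of $\beta$ is sharp, as the chain is localized for $\beta>2$. This carries the limit law of Biskup and Huang from the hierarchical lattice to a translation-invariant model, throughout its subcritical phase. The proofs use no expansion and no small parameter.

## 1. Introduction

### 1.1 Background

The centered maximum of a logarithmically correlated field is expected to converge to a randomly shifted Gumbel law. This is a theorem for Branching Random Walks [2], for the planar Gaussian Free Field (GFF) [7, 11], for general Gaussian fields [14, 24] and for the massive sine-Gordon field [4].

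Integer-valued fields are harder, because integrality is not a small perturbation and at low temperature it destroys the logarithmic correlations. The DG model on $\mathbb Z^2$ has a roughening transition [18]. Its scaling limit is Gaussian at high temperature [5] and, according to the recent preprint [27], in the whole rough phase. For its maximum, there are bounds at high temperature [21, 34] and sharp asymptotics at low temperature [23]. Biskup and Huang [6] obtained a limit law for all subcritical temperatures after replacing $\mathbb Z^2$ by a hierarchical lattice. There the renormalization group acts on functions of one variable and the field is a tree-indexed Markov chain.

We treat the other classical logarithmically correlated DG model, the chain with inverse-square interaction. Kjaer and Hilhorst [22] found a self-dual point for one such interaction. Fröhlich and Zegarlinski [19] proved localization at low temperature. Garban [20] proved, for a particular interaction at high temperature, that the integers are invisible in the scaling limit; see also [13]. Invisibility was predicted to persist up to the transition [32]. In the theory of dissipative quantum systems, the transition is that of Schmid [31]. We know of no earlier sharp result on the maximum of this chain.

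### 1.2 Overview

We prove the limit law in the entire subcritical phase. Three arguments take the place of the tree structure.

First, we show that the effective potentials decay up to the critical point. A monotone limit of the dual Coulomb gas is covariant under diffeomorphisms of the circle, and the resulting Ward identities have only one solution. Second, the effective potentials are semiconcave, which turns a bound on one variance into a coupling with a Gaussian field. Third, the FKG inequality lets us read off independence of distant maxima from exponential moments at one and two points.

## 2. Main results

### 2.1 The model and convergence of the maximum

Let $J:\mathbb N\to(0,\infty)$ obey $J(r)=r^{-2}+O(r^{-4})$. Examples are $r^{-2}$ and the self-dual choice $(r^2-\frac14)^{-1}$. On $\mathbb Z_N:=\mathbb Z/N\mathbb Z$ put $J_N(x):=\sum_{j\in\mathbb Z}J(|x+jN|)$ for $x\ne0$. The DG chain is the law on $\mathbb Z^{\mathbb Z_N}$ given by
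$$P_{N,\beta}(\varphi)\propto\exp\Big\{-\frac\beta2\sum_{\{x,y\}}J_N(x-y)(\varphi_x-\varphi_y)^2-\frac\beta2\bar\varphi^{\,2}\Big\},\qquad\bar\varphi:=\frac1N\sum_x\varphi_x .$$
The last term makes the law normalizable, like the mass term in [6]. We write the exponent as $-\frac12(\varphi,A\varphi)$. Then $A$ is a Fourier multiplier with $A(0)=\beta/N$ and
$$A(p)=\pi\beta|p|+O(p^2),\qquad0<|p|\le\pi. \tag{2.1}$$
Set
$$T:=\log N,\qquad v:=\frac1{\pi^2\beta},\qquad\alpha:=\sqrt{2/v},\qquad m_N:=\alpha vT-\frac3{2\alpha}\log T .$$
Let $\mathcal Z\in(0,\infty)$ be the total mass of the critical chaos of the Gaussian field on $\mathbb R/\mathbb Z$ with covariance $\beta^{-1}-v\log|2\sin\pi(\theta-\theta')|$; see (6.1).

**Theorem 2.1 (Limit law of the maximum).** *For every $\beta\in(0,2)$ there are numbers $a_N=m_N+O(1)$ such that*
$$\sup_{u\in\mathbb Z}\Big|P_{N,\beta}\big(\max_x\varphi_x\le u\big)-E\exp\big\{-\mathcal Z\,e^{-\alpha(u-a_N)}\big\}\Big|\underset{N\to\infty}\longrightarrow0 .$$

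In particular, $\max\varphi-\lfloor a_N\rfloor$ converges in law along every sequence on which the fractional part of $a_N$ converges. The range of $\beta$ is the entire subcritical phase:

**Theorem 2.2 (Localization).** *For every $\beta>2$ we have $\sup_{N,x}E_{N,\beta}(\varphi_x-\varphi_0)^2<\infty$.*

### 2.2 Discussion

The constants $v$ and $\alpha$ and the variable $\mathcal Z$ are those of the real-valued chain at the same $\beta$. The integers and the short-range part of $J$ thus affect the limit only through rounding and a bounded deterministic shift, as in [6]. We do not prove that $a_N-m_N$ converges, although we expect it. We also say nothing about $\beta=2$, or about $\mathbb Z^2$, where the stiffness is renormalized.

Our debts are as follows.

- Deducing extremal behavior from a renormalization group coupling is the strategy of [4, 6]. The continuous-scale coupling of Section 6 is that of [4].
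- All our comparisons of lattice Gaussians come from the inequality of Regev and Stephens-Davidowitz [30], which has precursors in [17].
- Section 4.2 is a probabilistic version of an argument from the classification of conformal boundary states of the free boson [16].
- The tracing of a defect through scales in Section 5 is inspired by work on inverse-square percolation [15].
- Lemma 7.3 is a variant of the Seneta–Heyde argument [3, 12].

### 2.3 Outline

Section 3 sets up the two main tools. Sections 4 and 5 prove the decay of the effective potentials, and Theorem 2.2. Section 6 constructs the coupling and proves tightness. Section 7 proves Theorem 2.1. Constants $c,C$ may change from line to line.

## 3. Two main tools

### 3.1 Gaussian measures on groups

Let $G$ be a closed subgroup of a Euclidean space. Let $E_G$ be expectation for the law on $G$ with density proportional to $e^{-|\gamma|^2}$, and put
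$$f_G(x):=\frac{\int_Ge^{-|x+\gamma|^2}d\gamma}{\int_Ge^{-|\gamma|^2}d\gamma}=e^{-|x|^2}E_Ge^{-2\langle x,\gamma\rangle}.$$
By [30, Theorem 2.1], applied after factoring out the identity component of $G$,
$$f_G(x+y)f_G(x-y)\ge f_G(x)^2f_G(y)^2. \tag{3.1}$$

**Lemma 3.1.**

1. *$f_G$ is a characteristic function, $f_G(x)\ge e^{-|x|^2}$, and $E_Ge^{\langle x,\gamma\rangle}\le e^{|x|^2/4}$.*
2. *If $L$ is a linear contraction with $LG\subseteq G'$, then $f_G(x)\le f_{G'}(Lx)$ and $E_{G'}e^{i\langle u,\gamma\rangle}\le E_Ge^{i\langle u,L\gamma\rangle}$.*
3. *If $B$ is positive semidefinite, then $E_Ge^{-\langle\gamma,B\gamma\rangle}\ge\det(1+B)^{-1/2}$.*

*Proof.* Let $G^\circ:=\{u:\langle u,G\rangle\subseteq\pi\mathbb Z\}$. Poisson summation gives $f_G(x)=E_{G^\circ}e^{2i\langle x,\gamma\rangle}$. With Jensen's inequality, this yields (1).

By (3.1), $f_G(x+y)+f_G(x-y)\ge2f_G(x)f_G(y)$. For $G\subseteq G'$, integration over $y\in G'/G$ gives $f_G\le f_{G'}$. A contraction $L$ is the first component of an isometry $(L,L')$. This isometry maps $G$ into the product of $G'$ and a vector space, so the first claim in (2) follows. The second claim is the first one for $L^*$ and the dual groups.

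For (3), take $G'$ to be the whole space and average over a Gaussian $u$. ∎

By (1), $\sqrt{1-f_G}$ is subadditive and $|f_G(x)-f_G(y)|\le\sqrt2|x-y|$.

### 3.2 Pin systems

Let $\mathfrak m$ be the standard Cauchy law, and let $\mathfrak m_I$ be the uniform law on an interval $I$. A *charge* is a signed measure on $\mathbb R$ with bounded density relative to $\mathfrak m$. A neutral charge $\rho$ with primitive $F$ has energy
$$\mathcal E(\rho):=-\iint\log|x-y|\,\rho(dx)\rho(dy)=\frac12\int|p||\hat F(p)|^2dp=\pi\min_{\mathbf j}\int|\mathbf j|^2 .$$
The minimum is over divergence-free flows in the upper half-plane with boundary flux $\rho$. We use three estimates.

**(E1)** If $F$ is supported in an interval of length $h$, or has mean zero on each cell of a grid of mesh $h$, then $\|F\|_2^2\le Ch\,\mathcal E(\rho)$. This is the Poincaré inequality for $\mathcal E(\rho)=\frac12\iint(F(x)-F(y))^2(x-y)^{-2}$.

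**(E2)** For each $\delta>0$ there is $R$ such that $\mathcal E(\sum\rho_i)\le(1+\delta)\sum\mathcal E(\rho_i)$ whenever the $\rho_i$ are neutral and supported in intervals with disjoint $R$-fold enlargements. Indeed, for support in $[-1,1]$, the stream function of the optimal flow is $O(\mathcal E^{1/2}|z|^{-1})$ by (E1). Cutting it off at radius $R$ increases the energy by a factor $1+O(R^{-2})$.

**(E3)** Let $g$ range over the differences $\mathfrak m_I-\mathfrak m_{I'}$ of adjacent cells in grids whose meshes form a geometric sequence of ratio at least 2. Then $\mathcal E(\sum c_gg)\le C\sum c_g^2$. This is dual to the bound
$$\sum_g\langle g,\omega\rangle^2\le C\iint\frac{(\omega(x)-\omega(y))^2}{(x-y)^2}\,dx\,dy,$$
which follows from Jensen's inequality. If all meshes are at most 1, only $|x-y|\le2$ is needed in the integral.

A *pin system* $\mathcal P=(u_i)$ is a finite family of compactly supported bounded probability densities. Fix $\Delta,\sigma>0$. For a charge $g$ of integer mass, define
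$$f^{\Delta,\sigma}_{\mathcal P}(g):=\frac{Z(g)}{Z(0)},\qquad Z(g):=\sum_q\exp\Big\{-\Delta\mathcal E\Big(g+\sum_iq_iu_i\Big)-\sigma|q|^2\Big\},$$
where $q$ runs over the integer vectors that make the total charge neutral. This is a function of the form $f_G$. So it increases when pins are added or $\Delta,\sigma$ decrease, and it is equicontinuous in $g$.

It also equals $Ee^{2\pi i\langle g,\omega\rangle}$ for a random linear functional $\omega$. Here $\langle g,\omega\rangle$ is real for neutral $g$ and is defined modulo 1 otherwise. By Lemma 3.1(1),
$$Ee^{\langle g,\omega\rangle}\le e^{\Delta\mathcal E(g)/4\pi^2}\qquad\text{for neutral }g. \tag{3.2}$$

Let $\mathcal L_\varepsilon(I)$ consist of the uniform densities on those cells of a grid of mesh $\varepsilon$ that meet $I$. Limits as $\varepsilon\to0$ allow arbitrary grid offsets. Call $\mathcal P$ *$(\varepsilon,M)$-regular* if each $u_i$ is at most $M/\varepsilon$ and is supported in an interval of length $M\varepsilon$, and each interval of length $\varepsilon$ meets at most $M$ supports.

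**Lemma 3.2.** *Given $\Delta<\Delta'$, $\sigma$ and $M$, there is $\sigma'$ such that $f^{\Delta,\sigma}_{\mathcal L_\varepsilon(I)}\ge f^{\Delta',\sigma'}_{\mathcal P}$ for every $\varepsilon$ and every $(\varepsilon,M)$-regular $\mathcal P$ whose supports meet $I$.*

*Proof.* Move each $u_i$ to a cell $u_i'$ of $\mathcal L_\varepsilon(I)$ that meets its support. The charge $\rho:=\sum q_i(u_i'-u_i)$ and its primitive obey $\|\rho\|_2^2\le C|q|^2/\varepsilon$ and $\|F\|_2^2\le C\varepsilon|q|^2$. Hence $\mathcal E(\rho)\le C|q|^2$. By the triangle inequality, the move is a contraction once $\sigma'$ is large. ∎

## 4. Screening

The goal of this section is to show that, for $\Delta<1$, the field $\omega$ is asymptotically a constant integer wherever there are pins.

### 4.1 A hierarchical lower bound

**Proposition 4.1.** *Let $\Delta<1$ and let $g$ have mass one. There is $c>0$ such that $\liminf_{\varepsilon\to0}f^{\Delta,\sigma}_{\mathcal L_\varepsilon[0,1]}(g)\ge c$ for all $\sigma$.*

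*Proof.* Pick $\Delta<\Delta'<\Delta''<1$ with $\Delta''>\frac12$, and a large integer $b$. Cut $[0,1]$ into $3b$ equal intervals, keep the middle $b$, and repeat this $n$ times. By Lemma 3.2, it suffices to bound $f^{\Delta',\sigma}_{\mathcal P}(g)$ for all $\sigma$ and all large $n$, where $\mathcal P$ consists of the leaves of this tree.

To an inner vertex $I$ attach the rectangle $I\times[|I|/3b,|I|]$, and to a leaf the square $I\times[0,|I|]$. These sets have disjoint interiors. In each rectangle there is a unit flow that enters uniformly above any given child and leaves uniformly through the top, with $\pi\int|\mathbf j|^2\le\log b+C_0$. (Take it radial about the child, except near its two ends.) A superposition of these flows with weights $Q_1,\dots,Q_b$ has energy at most $S(Q_1,\dots,Q_b)$, for a positive semidefinite form $S$ whose diagonal entries equal $\log b+C_0$.

Add vertical flows in the squares, and a fixed flow from the top of the unit square to $g$. The triangle inequality gives
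$$\Delta'\mathcal E\Big(\sum q_iu_i-Qg\Big)+\sigma|q|^2\le\Delta''\sum_IS(\text{charges of the children of }I)+\sigma'|q|^2+C_1Q^2,$$
where $Q=\sum q_i$ and $\sigma'\ge\sigma+\pi$ is arbitrary. Hence $f_{\mathcal P}^{\Delta',\sigma}(g)\ge e^{-C_1}a_n(1)$, where $a_0(Q):=e^{-\sigma'Q^2}$ and
$$a_{l+1}(Q)\propto\sum_{Q_1+\dots+Q_b=Q}e^{-\Delta''S(Q_1,\dots,Q_b)}\prod_ia_l(Q_i),\qquad a_{l+1}(0)=1 .$$

The terms with a single nonzero $Q_i$ multiply $a_l(Q)$ by $b\exp\{-\Delta''Q^2(\log b+C_0)\}$. For large $b$, this factor is at least 3 when $|Q|=1$ and at most $\frac14$ when $|Q|\ge2$. The remaining nonzero terms are positive and at least quadratic. Put $y_l:=a_l(1)$ and $z_l:=\sum_{|Q|\ge2}a_l(Q)$. We get a number $t>0$, independent of $\sigma'$, such that $z_l\le y_l\le t$ implies $y_{l+1}\ge2y_l$ and $z_{l+1}\le y_l$.

Note that $z_0\le y_0$. For $n$ large and $\sigma'=\sigma+\pi$, we thus have $\max_{l\le n}y_l\ge t$. This maximum tends to zero as $\sigma'\to\infty$, so some $\sigma'$ makes it equal to $t$. Then $y_l$ is increasing, and $y_n=t$. ∎

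### 4.2 Ward identities

**Proposition 4.2.** *For $\Delta<1$ and $g$ of integer mass,*
$$\lim_{M\to\infty}\ \inf_\sigma\ \liminf_{\varepsilon\to0}f^{\Delta,\sigma}_{\mathcal L_\varepsilon[-M,M]}(g)=1 .$$

*Proof.* By subadditivity we may assume that $g$ has mass one. The limit exists by monotonicity; call it $c_\infty$. Fix $\Delta<\Delta_1<\Delta_2<1$ with $\Delta_2$ rational. Identify $\mathbb R\cup\{\infty\}$ with the unit circle by $w=(x-i)/(x+i)$. Then $\mathfrak m$ becomes the uniform measure, and
$$\mathcal E(\rho-\rho_0\mathfrak m)=-\iint\log|w-w'|\,d\rho\,d\rho=\sum_{n\ge1}\frac{|\rho_n|^2}n,\qquad\rho_n:=\int w^nd\rho .$$

*Step 1: a covariant limit.* Consider the real and imaginary parts of the vector fields $(w^{l+1}-w)\partial_w$, $l\in\mathbb Z$. They fix the point at infinity. Let $\psi_0=\mathrm{id},\psi_1,\dots$ enumerate the group generated by their flows at rational times and by the rational translations. Put
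$$\mathcal P_{K,k}:=\bigsqcup_{j\le k}\psi_j\mathcal L_{\varepsilon_K}[0,1],\qquad k\le K .$$
These systems are $(\varepsilon_K,M_K)$-regular and lie in $[-M_K,M_K]$, with $M_K$ independent of $\varepsilon_K$. By Lemma 3.2 we can choose $\sigma_K$ and then an arbitrarily small $\varepsilon_K$ so that
$$f^{\Delta_1,\sigma_K}_{\mathcal P_{K,K}}(g)\le c_\infty+1/K. \tag{4.1}$$
We take $\varepsilon_K$ so small that the finitely many uses of Proposition 4.1 below apply.

Along a subsequence of $K$, the functions $f^{\Delta_2,\sigma_K}_{\mathcal P_{K,k}}$ converge for every $k$. The limits increase with $k$ to a function $f$. For each $\psi$ in the group, $\psi\mathcal P_{K,k}$ lies between $\mathcal P_{K,k'}$ and $\mathcal P_{K,k''}$, where $k',k''$ are independent of $K$ and diverge with $k$. So we can let $k$ grow slowly with $K$ and obtain systems $\mathcal P_K$ with
$$f^{\Delta_2,\sigma_K}_{\psi\mathcal P_K}\to f\qquad\text{for every }\psi. \tag{4.2}$$
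Proposition 4.1 gives $y:=f(\mathfrak m)>0$.

*Step 2: the identities.* For $Q\in\{0,1\}$, let $E^Q$ be expectation for $\rho=\sum q_iu_i$ with $\sum q_i=Q$, under the weight $\exp\{-\Delta_2\mathcal E(\rho-Q\mathfrak m)-\sigma_K|q|^2\}$. For neutral $h$,
$$f_{\mathcal P}(h-Q\mathfrak m)=f_{\mathcal P}(Q\mathfrak m)\,e^{-\Delta_2\mathcal E(h)}\,E^Qe^{-2\Delta_2\mathcal E(\rho-Q\mathfrak m,\,h)}. \tag{4.3}$$
Hence the variables $\rho_n/\sqrt{|n|}$ are uniformly sub-Gaussian. Their joint moments converge as $K\to\infty$, and by (4.2) the limits are the same for all $\psi\mathcal P_K$.

Let $\psi^t$ be one of our flows. Replacing $\mathcal P_K$ by $\psi^t\mathcal P_K$ pushes $\rho$ forward and multiplies its weight by $e^{\mathcal K_t}$, where
$$\mathcal K_t:=\Delta_2\iint\log\frac{|\psi^t(w)-\psi^t(w')|}{|w-w'|}\,d\rho\,d\rho .$$
The kernel is smooth. So $\mathcal K_t/t$ and the first two derivatives of $\mathcal K_t$ are $O(1+\sum_{n\ge1}n^{-3}|\rho_n|^2)$, a quantity with a uniformly bounded exponential moment. Expectations of polynomials in the $\rho_n$ therefore have uniformly bounded second derivatives near $t=0$. Since their limits are constant on rational $t$, their first derivatives at zero tend to zero.

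The same applies to $f_{\psi^t\mathcal P_K}(\mathfrak m)/f_{\mathcal P_K}(\mathfrak m)=E^1e^{\mathcal K_t}/E^0e^{\mathcal K_t}$. Thus $E^1\mathcal K_0'=E^0\mathcal K_0'$ in the limit.

For the complex field $w^{l+1}\partial_w$, the derivative $\rho_n'$ is $n\rho_{n+l}$, and $\mathcal K'_0=\Delta_2\Xi_l$. Here $\Xi_0=0$ and, for $l\ge1$,
$$\Xi_l=Q\rho_l+\sum_{j=1}^{l-1}\rho_j\rho_{l-j},\qquad\Xi_{-l}=-\overline{\Xi_l}.$$
In the limit, $E^0\rho_j\rho_{j'}=0$ for $j,j'\ge1$. Indeed, the limiting covariance is a bounded, translation-invariant bilinear form on $\dot H^{1/2}(\mathbb R)$, so it vanishes on pairs of functions with only positive frequencies. Hence $E^0\mathcal K_0'=0$. We conclude that, for all polynomials $F$ and in the limit,
$$E^1(\mathcal W_l-\mathcal W_0)F=0,\qquad\mathcal W_lF:=\sum_{n\ne0}n\rho_{n+l}\frac{\partial F}{\partial\rho_n}+\Delta_2\Xi_lF,\qquad\rho_0=1. \tag{4.4}$$

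*Step 3: uniqueness.* The Gaussian law with density proportional to $\prod_{n\ge1}e^{-\Delta_2|\rho_n|^2/n}$ solves (4.4). To check this for $l\ge1$, use $\Delta_2E\rho_nF=|n|E\,\partial F/\partial\rho_{-n}$. The terms $n$ and $-n-l$ cancel for $n>0$, and the terms $-l\le n<0$ cancel against $\Xi_l$. The case $l<0$ is the conjugate, and $l=0$ is rotation invariance.

We claim that (4.4) determines all moments. For partitions $\lambda,\mu$, write $\rho_\lambda:=\prod\rho_{\lambda_i}$. Apply (4.4) with $l=\lambda_1$ and $F=\rho_{\lambda\setminus\lambda_1}\bar\rho_\mu$. For fixed $\mu$ and $|\lambda|\ge1$, this is a square linear system for the moments $E^1\rho_\lambda\bar\rho_\mu$. Its right-hand side involves only moments with smaller $|\lambda|$.

The matrix of the system is $\Delta_2(1+\mathsf N)+\mathsf B$, where $\mathsf N$ and $\mathsf B$ have integer entries. The matrix $\mathsf N$ is nilpotent, since it splits one part into two. So the determinant is a monic integer polynomial in $\Delta_2$, and it cannot vanish at a rational point of $(0,1)$. Induction on $|\lambda|$ first settles $\mu=\varnothing$. Conjugation then settles $\lambda=\varnothing$, and the induction now gives all moments.

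The limit law is therefore the Gaussian one. By (4.3) and continuity,
$$f(h)=y\qquad\text{for every charge }h\text{ of mass one}. \tag{4.5}$$

*Step 4: conclusion.* Let $\omega$ have characteristic functional $f$ on neutral charges. Let $\mathcal D_n:=\sum_{j=1}^nj|\hat\omega_j|^2$, in terms of Fourier coefficients on the circle, and let $\mathcal D:=\lim\mathcal D_n$. On $\{\mathcal D<\infty\}$, the functional $\omega$ is bounded in the energy norm, so it tends to zero on distant translates of any neutral charge. By stationarity, $P(0<\mathcal D<\infty)=0$.

We next show that $P(\mathcal D=0)\le y$. Let $h_1,\dots,h_k$ be well separated integer translates of $h_0:=\mathfrak m_{[0,1]}$. Enlarge the lattice of $\mathcal P_K$ by the charges $\sum t_j(h_j-h_0)$, $t\in\mathbb Z^k$, with the additional weight $e^{-|t|^2}$. In the limit, the value of the enlarged system at $h_0$ is
$$\frac{\sum_te^{-|t|^2}f(h_0+\sum t_j(h_j-h_0))}{\sum_te^{-|t|^2}f(\sum t_j(h_j-h_0))}\le\frac y{P(\mathcal D=0)} .$$
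Here we used (4.5) and the positivity of the Gaussian theta function.

For a lower bound, retain only the $k$ corresponding translates of $\mathcal L_{\varepsilon_K}[0,1]$, and require $-t_j$ to equal the total charge of the $j$-th translate. By (E2) and Lemma 3.1(2), the value is at least $P(S_k=1)/P(S_k=0)$. Here $S_k$ is a symmetric random walk with step weights $e^{-Q^2}f^{\Delta_3,\sigma_K}_{\mathcal L_{\varepsilon_K}[0,1]}(Qh_0)$, for some $\Delta_3\in(\Delta_2,1)$. By Proposition 4.1, the characteristic function of a step is nonnegative and lies between $1-C\theta^2$ and $1-c\theta^2$, uniformly in $K$. So the ratio is $1-O(1/k)$, and $P(\mathcal D=0)\le y$ follows.

Finally, let $1/t:=1/\Delta_1-1/\Delta_2$, so that $\Delta_1\mathcal E(\rho)\le\Delta_2\mathcal E(\rho+\gamma)+t\mathcal E(\gamma)$. Let $\gamma$ be a random neutral trigonometric polynomial of degree $n$ with density proportional to $e^{-t\mathcal E(\gamma)}$. Lemma 3.1(2), (4.1) and (4.5) give
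$$c_\infty\ge\frac{Ef(g+\gamma)}{Ef(\gamma)}=\frac y{Ee^{-c\mathcal D_n}}\ \underset{n\to\infty}\longrightarrow\ \frac y{P(\mathcal D=0)}\ge1 .\qquad∎$$

### 4.3 Pins on a fixed interval

**Proposition 4.3.** *Let $\Delta<1$ and $\sigma>0$, and let $g$ have integer mass and support in $[0,1]$. Then $f^{\Delta,\sigma}_{\mathcal L_\varepsilon[-3,3]}(g)\to1$ as $\varepsilon\to0$.*

*Proof.* The map $x\mapsto3\tanh(x/2)$ sends $\mathbb R$ into $(-3,3)$, and the image of $[0,1]$ covers $[0,1]$. It pulls $\mathcal E$ back to
$$\mathcal E^S(\rho):=\frac12\int|p|\coth(\pi|p|)|\hat F(p)|^2dp=:\mathcal E(\rho)+\mathcal B(\rho).$$
A superscript $S$ will refer to pin systems built with $\mathcal E^S$. The image of $\mathcal L_\varepsilon[-2L,2L]$ is $(\varepsilon,M(L))$-regular. By Lemma 3.2, it thus suffices to prove the claim for these $S$-systems, with any $\Delta<1$ and with dyadic grids. We may take $\varepsilon\to0$ first and then $L\to\infty$, provided the bounds are uniform in $\sigma$.

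The multiplier defining $\mathcal B$ is $O(1\wedge p^{-2})$. Consider neutral charges in $[-L,L]$, and restrict $F$ to have mean zero on each of $n$ equal subintervals. By (E1) and the min-max principle, the eigenvalues of $\mathcal B$ relative to $\mathcal E$ obey $\lambda_n\le C\min\{L/n,(L/n)^3\}$. Hence
$$\sum_n\log(1+\lambda_n)\le CL. \tag{4.6}$$

Fix $\Delta<\Delta'<1$ and an integer $n$. For $|x|\le L/2-1$ integer, let $\mathcal D_x$ be the sum of $\langle\mathfrak m_I-\mathfrak m_{I'},\omega\rangle^2$ over adjacent dyadic intervals $I,I'\subseteq[x,x+1]$ of equal length at least $2^{-n}$. Put $\mathcal D:=\sum_x\mathcal D_x$. We compare the two fields with pins $\mathcal L_\varepsilon[-L,L]$, parameter $\Delta'$, and energies $\mathcal E$ and $\mathcal E^S$.

Weighting a field by $e^{-\delta\mathcal D}$ amounts to adding continuous charges $\sum c_gg$ with weight $\exp\{-\pi^2|c|^2/\delta\}$. Passing from $\mathcal E$ to $\mathcal E^S$ decreases the partition function without these charges. By Lemma 3.1(3) and (4.6), it decreases the one with them by a factor at most $e^{CL}$. So
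$$E^Se^{-\delta\mathcal D}\ge e^{-CL}Ee^{-\delta\mathcal D}.$$
Proposition 4.2 and (3.2) give $E\mathcal D\le L$ once $L\ge L(n)$ and $\varepsilon$ is small. By Jensen's inequality, used twice, the mean of $\mathcal D$ in the weighted $S$-system is at most $CL/\delta$.

The estimate (E3) also holds for $\mathcal E^S$, because $|p|\tanh(\pi|p|)\ge c(p^2\wedge|p|)$. So, for small $\delta$, forgetting the continuous charges is a contraction into the $S$-system with parameter $\Delta$. That system therefore has $E^S\mathcal D\le CL$, and hence $E^S\mathcal D_x\le C$ for some $x$. Translating and adding pins, we obtain
$$E^S\mathcal D_0\le C\qquad\text{for the pins }\mathcal L_\varepsilon[-2L,2L],$$
with $C$ independent of $n$.

Moreover, $f^S(\mathfrak m_I)\to1$ as $\varepsilon\to0$ and then $|I|\to0$. To see this, keep only the pins within $|I|^{1/2}$ of $I$. There $\mathcal B\le C|I|^{1/2}\mathcal E$ by (E1), and a rescaled Proposition 4.2 applies.

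Now let $n\to\infty$ and take any subsequential limit of the dyadic averages of $\omega$ on $[0,1]$. Let $e_j$ be the sum of the squared differences of adjacent averages at level $j$. Then $\sum e_j<\infty$ almost surely. So the averages converge in $L^2[0,1]$, and the previous paragraph shows that the limit is integer-valued. Its variance on a cell of level $j$ is at most $C\sup_{i>j}e_i$. For large $j$, all averages at level $j$ are therefore close to integers, and adjacent ones are close to each other. The limit is thus a constant integer. The claim follows for dyadic step functions $g$, and then for all $g$ by continuity. ∎

## 5. Decay of the effective potentials

In Sections 5.1 and 5.2, $\Delta<1$ and $\sigma$ are fixed. The pins are unit cells covering all points within $20\ell$ of the intervals considered, where $\ell$ is the largest interval length in the statement. Write $\xi(I):=\langle\mathfrak m_I,\omega\rangle$ and $d(s):=\operatorname{dist}(s,\mathbb Z)$. A pair of adjacent intervals of equal length is *$\eta$-good* if both of its averages $\xi$ are within $\eta$ of the same integer. Otherwise it is *$\eta$-bad*.

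### 5.1 Bad pairs

Let $\Theta_\tau(s):=\sum_{Q\in\mathbb Z}e^{-\tau Q^2+2\pi iQs}$.

**Lemma 5.1.** *There is $R_0$ with the following property. Consider $n$ pairs of intervals of lengths at least $\ell_0$, whose $R_0$-fold enlargements are disjoint and covered by pins. Let $g_i$ be a convex combination of the two uniform densities in the $i$-th pair. Then*
$$E\prod_i\Theta_\tau(\langle g_i,\omega\rangle-s_i)\le\prod_i\Theta_\tau(0)\frac{\sum_Qa_i(Q)e^{-\tau Q^2}\cos2\pi Qs_i}{\sum_Qa_i(Q)e^{-\tau Q^2}}, \tag{5.1}$$
*where $a_i(Q)\in[0,1]$ tends to one as $\ell_0\to\infty$, uniformly for each $Q$. Moreover, for each $\eta\in(0,\frac14)$ and $\epsilon>0$, all $n$ pairs are $\eta$-bad with probability at most $\epsilon^n$, once $\ell_0$ is large.*

*Proof.* Divide the left side of (5.1) by its value at $s=0$, which is at most $\Theta_\tau(0)^n$. The ratio is the characteristic function of $(Q_i)$ in the lattice enlarged by the charges $\sum Q_ig_i$, with weight $e^{-\tau|Q|^2}$. Restrict to the sublattice in which each $Q_ig_i$ is neutralized by the pins in the sevenfold enlargement of its pair. By (E2) and Lemma 3.1(2), we get (5.1). Here $a_i(Q)$ is the value at $Qg_i$ of that local pin system, with a parameter $\Delta'<1$. Proposition 4.3 and equicontinuity give $a_i(Q)\to1$.

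If a pair with averages $\xi,\xi'$ is $\eta$-bad, then $d((1-t)\xi+t\xi')\ge\eta/2$ for a set of $t\in[0,1]$ of measure at least $\eta/4$. For small $\tau$, the indicator of this event is therefore at most
$$\frac8\eta\int_0^1dt\int_{s\in[0,1]:\,d(s)\ge\eta/4}\Theta_\tau\big((1-t)\xi+t\xi'-s\big)\,ds .$$
Each factor on the right of (5.1) tends to $\Theta_\tau(s_i)$. Take $\tau$ small and then $\ell_0$ large. ∎

**Proposition 5.2.** *There are $\eta\in(0,\frac14)$ and $c>0$ such that a pair of intervals of length $\ell$ is $\eta$-bad with probability at most $C\ell^{-c}$.*

*Proof.* Let $K$ be a large integer. Put $\ell_j:=\ell K^{j-n}$ for $0\le j\le n$, with $n$ chosen so that $\ell_0$ is large but bounded. Use nested grids of these meshes, and let $\xi_{j,i}$ be the average over the $i$-th cell at level $j$.

If all pairs of level $j$ inside a pair of level $j+1$ are $\eta$-good, then so is the latter. So a bad pair at level $n$ contains a nested sequence of bad pairs $(i_j,i_j+1)$, one for each level. There are at most $(2K)^n$ such sequences. Fix one, and let $x_j$ be the left end of its pair at level $j$.

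Let $R$ be a large multiple of $R_0$. Call the pair $(i,i+1)$ at level $j$ *near* if $|i-i_j|\le R$, and *far* if $R<|i-i_j|\le2K$. At each level $j<n$, one of the following occurs:

(a) some far pair is $\eta/2$-bad;

(b) some near pair has averages that differ by at least $\sqrt K$;

(c) with $\Lambda:=\sum_{r=R+2}^K1/r$,
$$\Big|\sum_{r=R+2}^K\frac{\xi_{j,i_j+r-1}-\xi_{j,i_j-r}}r\Big|\ge(1-\eta)\Lambda .$$

Indeed, if (a) fails, the far averages on each side are within $\eta/2$ of a single integer. Suppose that these two integers agree and that (b) fails. Then both averages in the chosen pair of level $j+1$ are within $\eta/2+4R^2K^{-1/2}\le\eta$ of this integer, a contradiction. So the integers differ, which gives (c).

We now bound the probability that one alternative occurs on a given set of $s$ levels.

For (a), far pairs from different levels have disjoint $R_0$-fold enlargements. Lemma 5.1 gives the bound $(4K\epsilon)^s$.

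For (b), fix the pairs and the signs, and apply (3.2) and (E3) to the sum of the differences. This gives $(CRe^{-cK})^s$.

For (c), carry the test charge of level $j$ along semicircles centered at $x_j$, with radii between $(R+1)\ell_j$ and $K\ell_j$. This flow has $\int|\mathbf j|^2\le\pi\Lambda$. The half-annuli for different levels are disjoint. So every signed sum of $s$ such test charges has energy at most $\pi^2\Lambda s$, and (3.2) gives the bound $2^s\exp\{-(1-\eta)^2\Lambda s/\Delta\}$.

Choose $\eta,\gamma>0$ with $(1-\eta)^2(1-2\gamma)>\Delta$. Either (a) or (b) occurs on $\gamma n$ levels, or (c) occurs on $(1-2\gamma)n$ levels. Recall that $\Lambda=\log K+O(1)$. Taking $K$ large and then $\epsilon$ small, the three bounds beat the number $(4K)^n$ of sequences and sets of levels by a factor $K^{-cn}$. ∎

### 5.2 Small fluctuations

From now on, $\mathfrak e(r)$ denotes a function of the form $C\exp\{-c\sqrt{\log r}\}$.

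**Proposition 5.3.** *For adjacent intervals $I,I'$ of length $r\ge1$, we have $E\langle\mathfrak m_I-\mathfrak m_{I'},\omega\rangle^2\le\mathfrak e(r)$.*

*Proof.* Let $K:=\lceil\exp\sqrt{\log r}\,\rceil$. For $\ell\ge\sqrt r$, let $U(\ell)$ be the supremum of $E\,d(\xi(I''))^2$ over the intervals $I''\subseteq I\cup I'$ of length $\ell$. Cut an interval of length $K\ell$ into $K$ cells, with averages $\xi_i$ and overall average $\bar\xi$.

Apply (5.1) with $\tau=1$ to a well separated positive fraction of these cells. Since $\Theta_1(s)\ge\Theta_1(0)e^{-Cd(s)^2}$, we get
$$E\exp\Big\{-C\sum_id(\xi_i-s)^2\Big\}\le e^{-cKd(s)^2}.$$
Use Markov's inequality and a union bound over $s\in K^{-1}\mathbb Z$. Outside an event of probability $Ke^{-cK^{1/3}}$, this gives
$$d(\bar\xi)^2\le CV+CK^{-2/3},\qquad V:=\frac1K\sum_i(\xi_i-\bar\xi)^2 .$$

By Proposition 5.2, all pairs of adjacent cells are good, except with probability $CKr^{-c}$. When they are, $d(\bar\xi)^2+V=K^{-1}\sum_id(\xi_i)^2$. Therefore
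$$U(K\ell)\le\frac C{C+1}U(\ell)+CK^{-2/3}.$$
Iterating about $\frac12\sqrt{\log r}$ times yields $U(r)\le\mathfrak e(r)$. The claim follows from Proposition 5.2, with (3.2) used on the bad event. ∎

### 5.3 Back to the ring

For a translation-invariant covariance $\Sigma$ on $\mathbb Z_N$ with density $g_\Sigma$, put
$$W_\Sigma(\chi):=\sum_{n\in\mathbb Z^{\mathbb Z_N}}g_\Sigma(n-\chi),\qquad w_\Sigma(\chi):=\frac{W_\Sigma(\chi)}{W_\Sigma(0)}=Ee^{2\pi i(q,\chi)} .$$
Here $q$ is integer-valued with law proportional to $e^{-2\pi^2(q,\Sigma q)}$. The *effective potential* is $V_\Sigma:=-\log w_\Sigma$. Its Hessian at zero is the form $\mathcal V_\Sigma(h):=4\pi^2E(q,h)^2$.

By (3.1), the Hessian is everywhere at most its value at zero. So
$$V_\Sigma(\chi+h)\le V_\Sigma(\chi)+(\nabla V_\Sigma(\chi),h)+\tfrac12\mathcal V_\Sigma(h). \tag{5.2}$$
Clearly also
$$|w_\Sigma(\chi+h)-w_\Sigma(\chi)|\le\mathcal V_\Sigma(h)^{1/2}. \tag{5.3}$$

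Fix $a<2\pi$ and $C$. Call $\Sigma$ *admissible at scale $\ell\le N$* if $\Sigma(p)^{-1}\le2a|\sin(p/2)|+C(p^2+\ell^{-1})$.

**Theorem 5.4.** *Let $\Sigma$ be admissible at scale $\ell$. If $|\hat h(p)|\le\ell(1+\ell|p|)^{-2}$, then $\mathcal V_\Sigma(h)\le\mathfrak e(\ell)$. If $I$ is an arc of length at most $\ell$, then $\mathcal V_\Sigma(1_I)\le C$.*

*Proof.* Fix $\Delta\in(a/2\pi,1)$. Let $F$ be supported in an arc of length at most $c\ell$, with $c$ small. Interpolate $F$ linearly, so that $\nabla F$ is a neutral charge. We claim that
$$\tfrac12(F,\Sigma^{-1}F)\le\Delta\mathcal E(\nabla F)+\sigma|\nabla F|^2 \tag{5.4}$$
for some constant $\sigma$.

On $\mathbb Z$, the multiplier $2a|\sin(p/2)|$ contributes at most $(a/2\pi)\mathcal E(\nabla F)+C|\nabla F|^2$. Its kernel is $O(x^{-2})$, so passing to the ring changes this by $O(N^{-2}\|F\|_1^2)$. By (E1), both this error and $\ell^{-1}|F|^2$ are small multiples of $\mathcal E(\nabla F)$. This proves (5.4).

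Now let $h$ be a tent function of height one and integer half-width $r\le c'\ell$. In the sum defining $w_\Sigma$, restrict to those $n$ that are supported within $25r$ of the tent. Their gradients are the neutral configurations of a system of unit pins. By (5.4) and Lemma 3.1(2),
$$w_\Sigma(sh)\ge f_{\mathcal P}^{\Delta,2\sigma}(s\nabla h)\,e^{-2\sigma s^2|\nabla h|^2}.$$
Letting $s\to0$, Proposition 5.3 gives $\mathcal V_\Sigma(h)\le\mathfrak e(r)$.

Write $\mathcal V_\Sigma(h)=N^{-1}\sum_pS(p)|\hat h(p)|^2$ with $S\ge0$. The tent satisfies $|\hat h(p)|\ge cr$ for $|p|\le\pi/r$, so
$$N^{-1}\sum_{|p|\le\pi/r}S(p)\le\mathfrak e(r)\,r^{-2}.$$
After adjusting constants, this holds for all $1\le r\le\ell$; for bounded $r$ use $S\le\Sigma^{-1}$, which follows from Lemma 3.1(1). Both claims follow by summing over dyadic $r$. ∎

*Proof of Theorem 2.2.* Let $\Sigma(p):=A(p)/(4\pi^2|1-e^{ip}|^2)$ for $p\ne0$, and let $\Sigma(0)\to\infty$. By (2.1), $\Sigma$ is admissible at scale $N$ with $a=4\pi/\beta<2\pi$. The law of $\nabla\varphi$ has a density relative to that of $q$, proportional to $\sum_{j\in\mathbb Z}e^{-\beta(\bar\varphi+j)^2/2}$. This density is bounded uniformly in $N$. Hence $E(\varphi_x-\varphi_0)^2\le C\mathcal V_\Sigma(1_{[0,x)})\le C$. ∎

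## 6. Coupling and tightness

From now on, $\beta<2$.

### 6.1 The Gaussian field

Let $\kappa\ge0$ be smooth, even and positive definite, with $\kappa(0)=1$. Take its support in $[-\frac14,\frac14]$, and so small that $v\hat\kappa(0)<1/\beta$.

Define Gaussian fields $\mathcal X_s$, $s\ge0$, on $\mathbb R/\mathbb Z$ with independent increments. The covariance of $\mathcal X_s-\mathcal X_0$ is $v\int_0^s\kappa(e^r(\theta-\theta'))dr$. The field $\mathcal X_0$ is smooth and stationary. Its Fourier coefficients have variance $v\int_0^\infty e^r\hat\kappa(2\pi ne^r)dr$ for $n\ne0$, and $\beta^{-1}-v\hat\kappa(0)$ for $n=0$. Then $\mathcal X_\infty$ is the field of Section 2.1.

Put $Y_s:=\alpha vs-\mathcal X_s$. By [12], almost surely as $s\to\infty$,
$$\min_\theta Y_s\to\infty,\qquad\int e^{s-\alpha Y_s}d\theta\to0,\qquad\int Y_se^{s-\alpha Y_s}d\theta\to\mathcal Z\in(0,\infty). \tag{6.1}$$

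On the ring, let $X_t(x):=\mathcal X_{T-t}(x/N)$ for $t\le T$. Extend this to $T\le t\le T+1$ by interpolating the covariance linearly to zero. Let $\Sigma_t$ be $A^{-1}$ minus the covariance of $X_t$.

By (2.1), the multiplier of $\Sigma_t$ is $v\int_{-\infty}^te^r\hat\kappa(e^rp)dr+O(1)$ for $t\le T$. It is at least $(1-\delta)/A(p)$ when $e^t|p|$ is large. So there is $t_0$ such that, for $t\ge t_0$, the covariance $\Sigma_t$ is positive and admissible at scale $e^t\wedge N$, with $\Sigma_t(x,x)\le Ct$. Adding an independent field of covariance $\Sigma_{t_0}$ to $X_{t_0}$ gives the Gaussian chain $X$, whose covariance is $A^{-1}$.

We use the following known facts.

**(G1)** The maximum of $\mathcal X_s$, centered by $\alpha vs-\frac3{2\alpha}\log(s\vee1)$, has a uniformly exponential upper tail [1]. With the same centering, the maximum over a grid of mesh comparable to $e^{-s}$ is tight [14].

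**(G2)** Let $S_i$ be a centered Gaussian random walk and let $\phi(i):=C\log(2+i)$. For $y\ge0$, the probability that $S_i\ge-y-\phi(i)$ for all $i\le n$ is $O((1+y)n^{-1/2})$; see [10, 28]. Splitting time into thirds, the probability that $S_i\ge-y-\phi(i\wedge(n-i))$ for all $i\le n$, and that $S_n+y\le z$, is $O((1+y)(1+z)^2n^{-3/2})$ for $z\ge0$.

### 6.2 The coupling

Write $W_t,V_t$ for $W_{\Sigma_t},V_{\Sigma_t}$. For a shift $s\in\mathbb R^{\mathbb Z_N}$, let $Q^s$ be the law of $((X_t),X)$ conditioned on $X+s$ being integer-valued, multiplied by $w_{\Sigma_{T+1}}(s)\le1$. Under $Q^s$ we call these variables $((\psi_t),\varphi)$. Thus $\varphi$ is the DG chain under $Q^0$.

On the past at time $t$, meaning the values at times $\ge t$, the measure $Q^s$ has density $W_t(\psi_t+s)/W_{T+1}(0)$ relative to the Gaussian law. By Girsanov's theorem,
$$\psi_t=X_t-\int_t^{T+1}\dot\Sigma_r\nabla V_r(\psi_r+s)\,dr, \tag{6.2}$$
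where $(X_t)$ has the original Gaussian law under the normalized measure.

Let $F$ be an event in the past at time $r$, and let $\|F\|:=\sup_sQ^s(F)$. The inequality (5.2) reads
$$e^{-(\nabla V_t(\chi),h)}W_t(\chi)\le e^{\mathcal V_{\Sigma_t}(h)/2}W_t(\chi+h).$$
Hence, for $t\le r$ and all real $\lambda$,
$$Q^s\big(1_Fe^{\lambda(\nabla V_t(\psi_t+s),h)}\big)\le\|F\|\,e^{\lambda^2\mathcal V_{\Sigma_t}(h)/2}. \tag{6.3}$$
The drift is thus sub-Gaussian with a small variance, even on rare events.

Let $\mathcal T:=\{T+1,T,T-1,\dots\}$. Call $r\in\mathcal T$ *bad for $x$* if the part of the integral in (6.2) over $[r,r+1]$ exceeds $r^{-2}$ in absolute value at $x$. Use (6.3) with $h=\dot\Sigma_t\delta_x$, together with Theorem 5.4 and Jensen's inequality in $t$. For large $r$ and $F$ in the past at time $r+1$, we get
$$Q^s(F,\ r\text{ is bad for }x)\le\|F\|\,e^{-r^6}. \tag{6.4}$$
The Cameron–Martin formula turns an exponential tilt of a later increment into a change of $s$. So, for $F$ in the past at time $r$,
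$$Q^s\big(F,\ |\psi_t(x)-\psi_r(x)|\ge z\big)\le2\|F\|\,e^{-z^2/Cr},\qquad t\le r. \tag{6.5}$$
The same bound holds for $\varphi_x-\psi_r(x)$, and for $X_t(x)-X_r(x)$.

### 6.3 Tightness

**Proposition 6.1.** *The variables $\max\varphi-m_N$ are tight. Moreover, for $\Gamma:=\{x:\varphi_x\ge m_N-\lambda\}$ with $\lambda$ fixed:*

1. *$\limsup_NP(\Gamma\cap E_N\ne\varnothing)$ tends to zero as $\limsup_N|E_N|/N\to0$, for deterministic sets $E_N$;*
2. *the probability that $k^{-1/2}(\alpha vk-\psi_{T-k}(x))\notin[\delta,1/\delta]$ for some $x\in\Gamma$ tends to zero as $N\to\infty$, $k\to\infty$ and $\delta\to0$, in this order.*

*Proof.* Define the barrier
$$b_t:=\frac{m_N}T(T-t)+y_0+C_2\log\big(2+t\wedge|T-t|\big).$$
For large $C_2$, (G1) shows that the event $\mathcal G:=\{X_t\le b_t-1\text{ for all }t\in\mathcal T,\ t\ge t_0\}$ has probability at least $1-Ce^{-cy_0}$. Fix $y_0$. The constants below may depend on it.

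Let $F_t(y)$ be the event that $\psi_r(x)\le b_r$ for all $r\in\mathcal T$ with $r\ge t$, and that $\psi_t(x)\ge b_t-y$. We claim that, for large $t\in\mathcal T$ and all $y\ge0$,
$$\|F_t(y)\|\le L\,t^Ce^{t-T+2\alpha y}. \tag{6.6}$$

If no $r\ge t$ is bad, the paths $\psi(x)$ and $X(x)$ differ by at most one. Tilt the Gaussian path so that its mean follows the linear part of the barrier. This costs a factor at most $CT^{3/2}e^{t-T+\alpha y}$. By (G2), the tilted probability is at most $C(1+y+\log t)^2(T-t+2)^{-3/2}$. This part is therefore at most half of the right side of (6.6), for large $L$.

For the rest, use downward induction on $t$. Suppose that $r\ge t$ is bad and that $b_{r+1}-\psi_{r+1}(x)\in[z,z+1)$. Then $F_t(y)$ forces $\psi_t(x)-\psi_{r+1}(x)\ge z-y-C$. Take the geometric mean of (6.4) and (6.5). These cases contribute at most
$$2\sum_{r\ge t}\sum_{z\ge0}\|F_{r+1}(z+1)\|\,e^{-r^6/2-(z-y-C)_+^2/Cr}\le L\,e^{2\alpha y-T}\sum_{r\ge t}e^{Cr-r^6/2}.$$
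For large $t$ this is less than the other half. This proves (6.6).

Now work under $Q^0$, on $\mathcal G$, and let $j\in\mathcal T$ be large. Split according to the largest bad scale and sum over $x$. The same computation shows that, outside an event of probability $\sum_{r\ge j}e^{Cr^2-r^6/2}$, no $r\ge j$ is bad for any site with $\varphi_x\ge m_N-j^2$ or $X_j(x)\ge m_N-j^2$.

Among the sites with no bad $r\ge j$, consider those with $b_j-\psi_j(x)\in[z,z+1)$ and $|\varphi_x-\psi_j(x)|\ge z'$. By (6.5) and (6.6), their expected number is at most $C\exp\{Cj+2\alpha z-z'^2/Cj\}$. Summing over $z$ has three consequences.

- For fixed $j$, the chance that such a site has $\varphi_x\ge m_N+\lambda$ tends to zero as $\lambda\to\infty$.
- With probability tending to one as $j\to\infty$, every site with $X_j(x)\ge m_N-j^2$ has $\varphi_x\ge m_N-j^3$. Such sites exist, by (G1).
- With probability tending to one as $j\to\infty$, every $x\in\Gamma$ has $X_j(x)\ge m_N-j^2$ and $|\psi_{T-k}(x)-X_{T-k}(x)|\le1$.

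The first two give tightness. By the third, it suffices to prove (1) and (2) on $\mathcal G$, for fixed $j$, with $X$ in place of $\psi$ and $\{x:X_j(x)\ge m_N-j^2\}$ in place of $\Gamma$. Each site belongs to this set with probability $O(1/N)$, which gives (1).

For (2), apply the Markov property at time $T-k$ in the tilted walk. By (G2), the expected number of offending sites is, in the limit $N\to\infty$, at most
$$C\,E\big[S_k^++\log k;\ \tau>k,\ S_k\notin[\delta\sqrt k,\sqrt k/\delta]\big],$$
where $\tau$ is the first time that $S_i<-C-\phi(i)$. The lower range contributes $O(\delta^2)+o(1)$, by (G2) up to time $k/2$ and the density bound $O(k^{-1/2})$ for the remaining steps. The upper range contributes $O(\delta)$, since $ES_{k\wedge\tau}^2\le C+vE(k\wedge\tau)\le C\sqrt k$. ∎

## 7. Limit law

### 7.1 Asymptotic independence

Let $\ell:=N/T^8$ and $D(x,y):=c_0\ell^{-2}\kappa((x-y)/\ell)$. For small $c_0$ and large $N$, the matrix $A+D$ has nonpositive off-diagonal entries. Indeed, $J(r)\ge cr^{-2}$ and $N^2J_N\ge\frac32-o(1)$. Put $\Sigma:=(A+D)^{-1}$ and $w:=w_\Sigma$. This $\Sigma$ is admissible at scale $\ell$, and $\Sigma(p)\le C\ell$.

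Let $\zeta$ be standard white noise. Given $h:=D\varphi+D^{1/2}\zeta$, the chain has the law
$$\mathsf P^h(\varphi)\propto\exp\big\{-\tfrac12(\varphi,(A+D)\varphi)+(h,\varphi)\big\}.$$
This law satisfies the FKG inequality and increases with $h$.

Call $h$ *tame* if $|h|$, $\ell|\nabla h|$ and $\ell^2|\nabla^2h|$ are everywhere $O(T/\ell)$. For tame $h$, Theorem 5.4 gives $\mathcal V_\Sigma(\Sigma h)\le T^C\mathfrak e(\ell)\le T^{-100}$. Completing the square and using (5.3), we get, uniformly in $g$,
$$\mathsf E^he^{(g,\varphi)}=e^{(g,\Sigma h)+(g,\Sigma g)/2}\big(w(\Sigma g)+O(T^{-50})\big). \tag{7.1}$$

For an arc $B$ and $u\in\mathbb Z$, let $F_{u,B}:=\{\max_B\varphi>\lfloor m_N\rfloor+u\}$ and
$$H_{u,B}:=(e^\alpha-1)^{-1}\sum_{x\in B}e^{\alpha(\varphi_x-\lfloor m_N\rfloor-u)}.$$
The two functions $H_{u,B}\pm1_{F_{u,B}}$ are increasing. Put also
$$\mathsf H(h):=\sum_x\exp\big\{\alpha(\Sigma h)(x)+\tfrac{\alpha^2}2\Sigma(x,x)-\alpha m_N\big\}.$$

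We use Gaussian fields $h=DX'+D^{1/2}\zeta$. Here $X'$ has covariance at most $A^{-1}$, and its mean is a fixed smooth function of $x/N$. Such an $h$ is tame with probability tending to one. The covariance of $\Sigma h$ is at most $A^{-1}-\Sigma$, and $A^{-1}(x,x)=vT+O(1)$. Hence
$$E\,\mathsf H(h)\le CT^{3/2}. \tag{7.2}$$

**Lemma 7.1.** *Let $h,h'$ be tame, with $h'\le h+T^{-6}/\ell$ within distance $\delta N$ of $B$. Then $\mathsf P^{h'}(F_{u,B})\le\mathsf P^h(F_{u,B})+CT^{-6}\mathsf H(h)$.*

*Proof.* Choose a tame $e\ge(h'-h)_+$ that equals $T^{-6}/\ell$ within $\delta N/2$ of $B$. The kernel of $\Sigma$ is nonnegative and has mass of order $\ell$. After normalization, its characteristic function is at least $1-C\ell|p|$. So only a fraction $O(\ell/N)$ of its mass lies beyond distance $\delta N/2$. Thus $\Sigma e\le CT^{-6}$ on $B$. By monotonicity and (7.1),
$$\mathsf P^{h'}(F_{u,B})-\mathsf P^h(F_{u,B})\le\mathsf E^{h+e}H_{u,B}-\mathsf E^hH_{u,B}\le CT^{-6}\mathsf H(h).\qquad∎$$

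**Lemma 7.2.** *For a fixed number of arcs $B$ at mutual distances at least $\delta N$, and for Gaussian $h$ as above,*
$$\mathsf P^h\Big(\bigcap_BF_{u,B}^{\,c}\Big)-\prod_B\big(1-\mathsf P^h(F_{u,B})\big)\to0\qquad\text{in probability}.$$

*Proof.* By Newman's inequality for associated variables [26], the difference is at most the sum over pairs of arcs of $\operatorname{Cov}^h(1_{F_{u,B}},1_{F_{u,B'}})$. By FKG, each term is at most $\operatorname{Cov}^h(H_{u,B},H_{u,B'})$.

Put $u_x:=\alpha\Sigma\delta_x$, $w_1:=w(u_x)$ and $\Sigma^*_{xy}:=1\wedge\Sigma(x,y)$. Note that $A^{-1}(x,y)$ is bounded at distances above $\delta N$. By (7.1), the expectation of the last covariance, restricted to tame $h$, is at most
$$CT^3N^{-2}\sum_{x,y}\big(|w(u_x+u_y)-w_1^2|+\Sigma^*_{xy}+T^{-50}\big). \tag{7.3}$$
The average of $\Sigma^*_{xy}$ is $O(\ell/N)=O(T^{-8})$.

Write $w(u_x\mp u_y)=\mathsf c_{xy}\pm\mathsf s_{xy}$, where $\mathsf c_{xy}$ and $\mathsf s_{xy}$ are the correlations of the cosines and of the sines of $2\pi(q,u_x)$ and $2\pi(q,u_y)$. The FKG inequality for $e^{\alpha\varphi_x}$ and $e^{-\alpha\varphi_y}$ under $\mathsf P^0$ gives $\mathsf c_{xy}+\mathsf s_{xy}\le w_1^2+C\Sigma^*_{xy}$. The kernel $\mathsf s$ is positive semidefinite, so its average is nonnegative. Hence $\mathsf c_{xy}-w_1^2$ has average at most $CT^{-8}$.

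On the other hand, (3.1) gives $\mathsf c_{xy}^2-\mathsf s_{xy}^2\ge w_1^4$. So $\mathsf c_{xy}\ge w_1^2$ and $\mathsf s_{xy}^2\le2(\mathsf c_{xy}-w_1^2)$. The average of $|w(u_x+u_y)-w_1^2|$ is therefore $O(T^{-4})$, and (7.3) is $O(1/T)$. ∎

### 7.2 A Gaussian law of large numbers

Put $\mathfrak g_k(y):=\sqrt{2/\pi}\,(vk)^{-3/2}\,y\,e^{\alpha y-y^2/2vk}$.

**Lemma 7.3.** *Given $\delta,\epsilon>0$, there is $L$ such that the following holds for all large $k$. For every measurable $\varpi:\mathbb R\to[0,1]$ supported in $[\delta\sqrt k,\sqrt k/\delta]$, with $\lambda:=\int\varpi\,\mathfrak g_k\,dy$,*
$$P\Big(\Big|e^k\!\int\varpi(Y_k(\theta))\,d\theta-\lambda\mathcal Z\Big|>\epsilon\lambda+L\Big)\le\epsilon .$$

*Proof.* Fix a large $k_0$. By (6.1), we may insert in the integral the indicator that $Y_s(\theta)>0$ for all $s\in[k_0,k]$. Let $\mathsf q_r$ be the transition density of Brownian motion with variance $v$, killed at zero. Given $Y_s(\theta)=z$ and survival up to time $s$, the integrand, including the factor $e^k$, has mean
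$$e^{s-\alpha z}K_s(z),\qquad K_s(z):=\int\varpi(y)e^{\alpha y}\mathsf q_{k-s}(z,y)\,dy .$$
For fixed $z>0$, the reflection principle gives $K_{k_0}(z)=(1+o(1))z\lambda$. So the conditional mean of the whole expression at time $k_0$ is $(1+o(1))\lambda\int Y_{k_0}e^{k_0-\alpha Y_{k_0}}d\theta$.

Two points at distance at least $e^{-s}$ evolve independently after time $s$. By Cauchy–Schwarz, the conditional variance is therefore at most
$$C\int d\theta\,e^{k_0-\alpha Y_{k_0}}\int_{k_0}^k\mu(ds)\int_0^\infty\mathsf q_{s-k_0}(Y_{k_0},z)\,e^{-\alpha z}K_s(z)^2\,dz,$$
where $\mu$ is Lebesgue measure plus a unit atom at $k$. We distinguish three cases.

- For $z\le\delta\sqrt k/2$, the bound $\mathsf q_r(z,y)\le Czy\,r^{-3/2}e^{-(y-z)^2/2vr}$ gives $K_s(z)\le Cz\lambda$. Since $\int_0^\infty\mathsf q_r(z',z)dr\le Cz$, this part is at most $C\lambda^2\int e^{k_0-\alpha Y_{k_0}}d\theta$.
- For larger $z$ and $s\le k-1$, we have $K_s(z)\le Ck\lambda$. The factor $e^{-\alpha z}$ makes this part $o(\lambda^2)$.
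- For $s\ge k-1$, we have $e^{-\alpha z}K_s(z)\le e$. This part is at most $C\lambda\int Y_{k_0}e^{k_0-\alpha Y_{k_0}}d\theta$.

The claim follows from Chebyshev's inequality and (6.1). ∎

### 7.3 Proof of Theorem 2.1

We show that every sequence of $N$ has a subsequence along which, for some $c_*\in(0,\infty)$,
$$\Phi(u):=\lim P\big(\max\varphi\le\lfloor m_N\rfloor+u\big)=E\exp\{-c_*\mathcal Ze^{-\alpha u}\},\qquad u\in\mathbb Z. \tag{7.4}$$
This suffices. Indeed, define $c_N$ by $P(\max\varphi\le\lfloor m_N\rfloor)=Ee^{-c_N\mathcal Z}$. Then (7.4) shows that $\log c_N$ is bounded, and that the theorem holds with $a_N:=\lfloor m_N\rfloor+\alpha^{-1}\log c_N$.

By tightness we may assume that the limit $\Phi$ exists.

*Step 1: a second coupling.* Sample the Gaussian chain with its decomposition, put $h:=DX+D^{1/2}\zeta$, and sample $\varphi$ from $\mathsf P^h$. The true law of $h$ has density proportional to $w(\Sigma h)$ relative to this Gaussian one. Since $w\le1$ and $w(\Sigma h)\to1$ in probability, the pair $(\varphi,h)$ has the correct law up to $o(1)$ in total variation.

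We must check that Proposition 6.1(2) holds here with $X_{T-k}$ in place of $\psi_{T-k}$. Gaussian regression gives $X_{T-k}=LX+\mathcal N$, where $L:=1-\Sigma_{T-k}A$ and $\mathcal N$ is independent of $(X,\zeta,\varphi)$. The pair $(\varphi,\psi_{T-k})$ of Section 6.2 has, up to $o(1)$, the law of $(\varphi,L\varphi+\mathcal N)$. By (7.1), given a tame $h$, each coordinate of $L(\varphi-X)$ is sub-Gaussian with variance $O(\ell/N)=O(T^{-8})$. So $\max|L(\varphi-X)|\to0$ in probability, as required.

*Step 2: local probabilities.* For large $k$, put $k':=k+2\log k$ and $n_k:=\lfloor e^kk^{3/2}\rfloor$. Place $n_k$ equal, equally spaced arcs $B$ on $\mathbb R/\mathbb Z$, leaving gaps of total length $k^{-1/4}$. Each gap is longer than $4e^{-k'}$. Let $B^+$ be $B$ enlarged by a quarter of a gap on each side. We use the same letters for the corresponding lattice arcs, chosen to be translates of each other.

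For a smooth $\chi$ on $\mathbb R/\mathbb Z$, put
$$h^\chi:=D\big(\chi(\cdot/N)+X_{t_0}-X_{T-k'}\big)+D^{1/2}\zeta .$$
By the Cameron–Martin formula, $E\,\mathsf P^{h^\chi}(F_{u,B})$ is equicontinuous in $\chi\in C^1$. Pass to a subsequence along which it converges, for all $k,u,B,\chi$, to a limit $\mathsf p_{u,B}(\chi)$.

This limit is covariant under rotations. By Lemma 7.1 and (7.2), it is an increasing function of $\chi|_{B^+}$. Adding $(A+D)1$ to $h$ raises $\varphi$ by one, and $A1=\beta/N$ is negligible in Lemma 7.1. So $\mathsf p_{u+1,B}(\chi+1)=\mathsf p_{u,B}(\chi)$.

The field $h$ of Step 1 differs from $h^\chi$ with $\chi=\mathcal X_{k'}$ by $D(X-X_{t_0})$. This is $O(N^{-1/3}/\ell)$ with high probability. By Lemma 7.1, we may also multiply $h^\chi$ by a smooth cutoff supported in $B^+$ without changing $\mathsf P^{h^\chi}(F_{u,B})$ in the limit. The truncated fields for different arcs are independent, as the covariances have finite range. Together with Lemma 7.2, this shows that
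$$P\Big(\bigcap_{B\in\mathcal S}F_{u,B}^{\,c}\Big)\to E\prod_{B\in\mathcal S}(1-\mathsf p_B),\qquad\mathsf p_B:=\mathsf p_{u,B}(\mathcal X_{k'}), \tag{7.5}$$
for every family $\mathcal S$ of arcs determined by $\mathcal X_k$.

For a compact interval $I\subset(0,\infty)$, let $\mathcal S(I)$ consist of the arcs at whose center $Y_k\in\sqrt k\,I$. The oscillation of $\mathcal X_k$ on every $B^+$ is at most $k^{-1/2}$, with probability tending to one. By Proposition 6.1, the right side of (7.5) for $\mathcal S=\mathcal S(I)$ tends to $\Phi(u)$ as $k\to\infty$ and then $I\uparrow(0,\infty)$.

*Step 3: the local probabilities are small.* Put
$$\varpi_u(y):=E\,\mathsf p_{u,B}\big(\alpha vk-y+\mathcal X_{k'}-\mathcal X_k\big).$$
This function is decreasing, and $\varpi_{u+1}(y)=\varpi_u(y+1)$.

Fix $\delta>0$, and apply Lemma 7.3 to the indicator of $[\delta\sqrt k/2,\delta\sqrt k/2+1]$. With high probability there are $e^{c\sqrt k}$ arcs, at mutual distances above $2e^{-k}$, such that $Y_k\le\delta\sqrt k$ on $B^+$. Given $\mathcal X_k$, their variables $\mathsf p_B$ are independent. So (7.5) gives
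$$\Phi(u)\le\big(1-\varpi_u(\delta\sqrt k)\big)^{e^{c\sqrt k}}+o(1).$$
Since $\Phi(u)>0$ for large $u$, the shift relation yields, for all $u$ and $\delta$ and for large $k$,
$$\varpi_u(\delta\sqrt k)\le e^{-c\sqrt k}. \tag{7.6}$$

Let $I\subseteq[\delta,1/\delta]$. By the Borell–TIS inequality, $|\mathcal X_{k'}-\mathcal X_k|\le\delta\sqrt k/4$ on a given $B^+$, except with probability $e^{-ck/\log k}$. On this event, monotonicity gives $\mathsf p_B\le2\varpi_u(\delta\sqrt k/3)$ for $B\in\mathcal S(I)$. By a first moment bound, $|\mathcal S(I)|\le e^{C\sqrt k}$ with high probability.

Given $\mathcal X_k$, each $\mathsf p_B$ is independent of all but $O(k^{3/2})$ of the others. Let $\mu_k:=\sum_{B\in\mathcal S(I)}E(\mathsf p_B\mid\mathcal X_k)$. By (7.6), both $\sum\mathsf p_B^2$ and the conditional variance of $\sum\mathsf p_B$ are $o(1+\mu_k)$ in probability. Therefore
$$\prod_{B\in\mathcal S(I)}(1-\mathsf p_B)-e^{-\mu_k}\to0\qquad\text{in probability}. \tag{7.7}$$

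*Step 4: identification of the limit.* Define measures on $(0,\infty)$ by
$$\nu_{u,k}(I):=n_ke^{-k}\int_{\sqrt kI}\varpi_u(y)\,\mathfrak g_k(y)\,dy .$$
By monotonicity and the oscillation bound, $\mu_k$ lies between the two integrals
$$n_k\int\varpi_u\big(Y_k(\theta)\pm2k^{-1/2}\big)\,1\{Y_k(\theta)\in\sqrt k\,I^\mp\}\,d\theta,$$
where $I^-$ and $I^+$ are any fixed intervals slightly smaller and slightly larger than $I$.

By (7.6), we may apply Lemma 7.3 to $n_ke^{-k}\varpi_u$, restricted to these ranges and multiplied by $e^{c\sqrt k}$. With probability tending to one, this gives
$$(1-o(1))\,\mathcal Z\nu_{u,k}(I^-)-o(1)\le\mu_k\le(1+o(1))\,\mathcal Z\nu_{u,k}(I^+)+o(1).$$
In particular, (7.5) and (7.7) show that the $\nu_{u,k}$ are locally bounded whenever $\Phi(u)>0$.

On the ranges considered, $\mathfrak g_k(y)=(e^{-\alpha}+o(1))\mathfrak g_k(y+1)$. Recall that $\varpi_{u+1}(y)=\varpi_u(y+1)$. Hence, along a subsequence of $k$, the measures $\nu_{u,k}$ converge vaguely to $e^{-\alpha u}\nu$ for all $u$, with a single measure $\nu$.

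Let $I$ increase to $(0,\infty)$ through continuity intervals of $\nu$. By Step 2 and (7.7),
$$\Phi(u)=E\exp\big\{-\nu((0,\infty))\,\mathcal Ze^{-\alpha u}\big\}.$$
Tightness forces $0<\nu((0,\infty))<\infty$. This proves (7.4), and with it Theorem 2.1. ∎
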